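\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\re}{\operatorname{Re}}

\title[Monotone tori in $\R^6$ with the same disc potential]
{Infinitely many monotone Lagrangian tori in $\R^6$ with the same disc potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Counts of Maslov index 2 discs do not classify monotone Lagrangian tori in
$\R^6$, even up to finite ambiguity. We exhibit infinitely many Laurent
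polynomials, each of which is the disc potential of infinitely many pairwise
non-symplectomorphic monotone tori. These tori are Lagrangian isotopic to
product tori, and those with the same potential become Hamiltonian isotopic
after multiplication by a circle. We tell them apart by a secondary invariant
with values in topological $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

The classification of Lagrangian tori in $(\R^{2d},\omega_0)$ is a basic
problem of symplectic topology. Holomorphic curves are most effective for
{\em monotone} tori, for which the area of a disc with boundary on the torus
is a fixed positive multiple of its Maslov index. Chekanov \cite{Che}
discovered monotone tori that are not equivalent to products of circles (see
also \cite{CS}), and Eliashberg and Polterovich \cite{EP} showed how to
recognize the four-dimensional example by counting discs. The algebraic
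counts $n(L,\beta)$ of Maslov index 2 discs through a point of $L$ are the
coefficients of a Laurent polynomial, the {\em disc potential}
$$W_L=\sum_\beta n(L,\beta)\,[\partial\beta]\in\Z[H_1(L)].$$

This invariant distinguishes Vianna's infinite family of tori in $\CP^2$
\cite{Vi}, its analogues in higher projective spaces \cite{CHW}, and the
infinitely many monotone tori in $\R^6$ constructed by Auroux \cite{Au}.
Brendel \cite{Br} studied further tori in $\R^6$, including non-monotone ones,
by means of displacement energy. Keating \cite{Ke} obtained infinitely many
monotone embeddings of $S^1\times\Sigma_g$ in $\R^6$ for $g\ge 2$, which
differ by soft invariants.

It is natural to ask how much the potential forgets. In $\CP^2$ it forgets
nothing, according to the classification recently announced by Adaloglou and
Hauber \cite{AH}. In $\R^6$ we know of no earlier example of two monotone
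tori with the same potential and monotonicity constant that were shown to be
inequivalent. We prove that there are infinite families of them.

\begin{theorem}\label{thm:main}
For each integer $n\ge3$ and each monotonicity constant, there are monotone
Lagrangian tori $L_0,L_1,L_2,\dots\subset(\R^6,\omega_0)$, pairwise
inequivalent under symplectomorphisms of $\R^6$, with the following
properties.
\begin{enumerate}
\item In a suitable basis of $H_1(L_j)$, every $L_j$ has the disc potential
$$W_n=\zeta_1(1+t)^n+\zeta_2(1+t).$$
\item Every $L_j$ is Lagrangian isotopic to a product torus.
\item The monotone tori $L_j\times S^1\subset\R^8$ are all Hamiltonian
isotopic to one another.
\end{enumerate}
\end{theorem}

\begin{remark}\ %
\begin{enumerate}
\item The potential $W_n$ records $n+3$ classes of discs, with total count
$2^n+2$. Letting $n$ vary therefore gives infinitely many tori for the same
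reason as in \cite{Au}. The new statement concerns a fixed $n$.
\smallskip
\item By (2), no invariant of smooth or Lagrangian isotopy separates the
$L_j$. By (3), a circle factor cannot be cancelled in the classification of
monotone tori.
\smallskip
\item We do not decide whether the potential of the product torus, or of one
of Auroux's tori, is shared by inequivalent tori. Our method uses the
reducibility of $W_n$; see \S\ref{s:comments}.
\end{enumerate}
\end{remark}

All the $L_j$ are images of one torus, lying in a conic bundle $X$, under
different embeddings of a neighborhood of the skeleton of $X$. We describe
$X$ in \S\ref{s:X}, the invariant in \S\ref{s:inv}, and the torus in
\S\ref{s:torus}. The embeddings are compared in \S\ref{s:proof}.

\section{A flexible conic bundle}\label{s:X}

Fix $n\ge3$, put $b=n-1$, and let
\begin{equation}
X=\{(x,y,z,w)\in\C^4\mid xy=h(z,w)\},\qquad h=z\,(z^bw-\tfrac12).
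\end{equation}
The curve $h=0$ has two disjoint smooth components. Hence $X$ is a smooth
hypersurface, and $c_1(X)=0$. We use the Liouville form
$\lambda_0=\frac14d^c\varphi$ and the K\"ahler form $\omega=d\lambda_0$, where
$$\varphi=|z|^2+|w|^2+\kappa(|x|^2+|y|^2)$$
and $0<\kappa\le1/b$ is small. The Liouville flow is complete. The group
$G=S^1\times S^1$ acts on $X$ by
$$(g_1,g_2)\cdot(x,y,z,w)=(g_1x,\ g_2y,\ g_1g_2z,\ (g_1g_2)^{-b}w).$$
This action preserves $\varphi$ and $u=z^bw$, and has the moment map
$$\mu=\tfrac12\bigl(\kappa|x|^2+|z|^2-b|w|^2,\ \kappa|y|^2+|z|^2-b|w|^2\bigr).$$

\begin{lemma}\label{l:crit}
The critical set of $\varphi$ on $X$ consists of a nondegenerate minimum at
the origin and a Morse--Bott circle $\Gamma\subset\{x=y=0\}$ of index $2$.
\end{lemma}

\proof
Differentiating along the complexified action shows that critical points lie
in $\mu^{-1}(0)$, where $|x|=|y|$. The only point of $\mu^{-1}(0)$ with $z=0$
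is the origin. Where $\rho=|z|$ is nonzero, $(x,y,z)$ are coordinates on $X$,
and
$$u=\tfrac12+xy/z,\qquad
\varphi=\rho^2+|u|^2\rho^{-2b}+\kappa(|x|^2+|y|^2).$$
At a critical point $\kappa\bar x+\bar u\rho^{-2b}y/z=0$. If $x\ne0$, this
gives $|u|=\kappa\rho^{2b+1}$ and $\bar u(u-\frac12)<0$, so $0<u<\frac12$.
The equation $\mu=0$ gives $\rho^2\le b|w|^2=b\kappa u\rho$. Thus
$\rho\le u<1$, which contradicts $u=\kappa\rho^{2b+1}$.

So $x=y=0$, $u=\frac12$ and $\rho^{2b+2}=b/4$, and these equations define a
critical circle $\Gamma$. The Hessian is positive in the $\rho$ direction.
The quadratic part of $\varphi$ in $(x,y)$ is
$\kappa(|x|^2+|y|^2)+\rho^{-2b}\re(xy/z)$. It has signature $(2,2)$, because
$\rho^{-2b-1}=4\rho/b>2\kappa$.
\endproof

A Weinstein domain of dimension $2d\ge6$ is {\em flexible} if its handles of
index $d$ are attached along loose Legendrians \cite{Mu,CE}. We need two facts
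about such a domain. First, any homotopy of its Morse function, fixed near the
boundary and without critical points of index greater than $d$, is realized
by a homotopy of flexible Weinstein structures \cite[Theorem 14.1]{CE}.
Second, the domain embeds symplectically in $\R^{2d}$ as soon as it has a
smooth embedding which pulls $\omega_0$ back to a form homotopic to its
symplectic form through nondegenerate forms (\cite{EM}; see also
\cite[\S2.3]{EOY}).

\begin{proposition}\label{p:flex}
The manifold $X$ is simply connected, and $(X,\omega)$ is the completion of a
Weinstein domain $(X_0,\lambda_1)$ which embeds symplectically in $\R^6$ and
has skeleton
$$S=\{o\}\sqcup A\sqcup B.$$
Here $A$ is an isotropic open $2$-cell, $B$ is a Lagrangian open $3$-cell, and
the closure of either cell is obtained by adding the point $o$.
\end{proposition}

\proof
The stable manifold of $\Gamma$ is a $G$-invariant Lagrangian
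$S^1\times\R^2$. It meets a small level sphere of $\varphi$ in a Legendrian
$G$-orbit $\Lambda$, whose meridians are the orbits of the subgroup
$g_1g_2=1$. By equivariant Gray stability we may identify this level with the
unit sphere of $T_0X=\C^3_{x,y,w}$. Then $|x|^2=|y|^2=b|w|^2$ on $\Lambda$.
On the part of the sphere where $xy\neq0$, put
$$\theta=\arg(xy),\qquad \rho e^{i\vartheta}=w/|y|,\qquad p=|x/y|^2-1.$$
The standard contact form, divided by $|y|^2$, becomes
$$d\theta+\rho^2d\vartheta+p\,d\arg x.$$
In these coordinates $\Lambda$ is the product of the zero section of $T^*S^1$
with the Legendrian knot
$$\ell_b=\{\rho^2=1/b,\ \vartheta+b\theta=\mathrm{const}\}\subset
(S^1\times\R^2,\ d\theta+\rho^2d\vartheta).$$
The knots $\ell_b$ are the standard Legendrian approximations of the
transverse core circle, and for $b\ge2$ the knot $\ell_b$ is a stabilization
of $\ell_{b-1}$ \cite[\S2]{EH}. We can shrink its zigzag as much as we like by
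a Legendrian isotopy supported in a ball, and multiply this isotopy by the
zero section. Hence $\Lambda$ has a loose chart disjoint from a meridian
$\{\mathrm{pt}\}\times S^1$.

Perturb the structure near $\Gamma$ by a function on $\Gamma$ with two
critical points. We get a critical point of index 2, whose stable manifold is
the disc spanning this meridian, and one of index 3, whose stable manifold is
the rest of $S^1\times\R^2$. The attaching sphere of the 3-handle inherits the
loose chart. So a large sublevel set $X_0$ is flexible.

The domain $X_0$ is homotopy equivalent to a solid torus with its boundary
collapsed, that is, to $S^2\vee S^3$. The 3-handle thus passes algebraically
zero times over the 2-handle. The complement of the belt sphere in the
intermediate level is the complement of a circle in $S^5$, so it is simply
connected, and the Whitney trick smoothly separates the two handles. We can
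therefore move their critical points to the same level. Realize this Morse
homotopy by flexible Weinstein structures. At the end no trajectory joins the
two points, and the skeleton has the stated form. Homotopic domains have
symplectomorphic completions \cite[Proposition 11.8]{CE}.

A link consisting of a circle and a 2-sphere in $S^5$ is smoothly trivial.
Since $\pi_2(SO(3))=0$ and $w_2(X)=0$, it follows that $X_0$ is diffeomorphic
to $(S^2\times D^4)\natural(S^3\times D^3)$. So it has an orientation
preserving embedding in $\R^6$. As $SO(6)/U(3)=\CP^3$, almost complex
structures on the oriented manifold $X_0$ are classified up to homotopy by
$c_1$. This class vanishes for both $\omega$ and $\omega_0$, and the embedding
theorem applies.
\endproof

\section{A secondary invariant of monotone tori}\label{s:inv}

\subsection{Curved complexes and $K$-theory}
Let $\TT$ be a complex algebraic torus, $R$ its ring of Laurent polynomials,
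and $W\in R$. Set
$$\TT_+=\{\re W>0\},\qquad K^*(W)=K^*(\TT,\TT_+),$$
where $K^*$ is complex topological $K$-theory. The semialgebraic pair
$(\TT,\TT_+)$ is exhausted by compact pairs $(Y,Y_+)$ whose inclusions are
homotopy equivalences. We work on one of these, as large as needed.

A {\em cycle} is a finite-dimensional $\Z/2$-graded Hermitian space with a
continuous family of odd self-adjoint operators $D$, parametrized by $Y$ and
invertible over $Y_+$. Adding the identity of a Hilbert space $H$ to the
even-to-odd part of $D$ gives a map
$(Y,Y_+)\to(\mathrm{Fred}\,H,GL(H))$. Let $\V(W)$ be the fundamental groupoid
of the space of such maps. The following facts are standard consequences of
the theorems of Atiyah--J\"anich and Kuiper (see \cite{At}).

Direct sum makes $\V(W)$ a symmetric monoidal groupoid in which all objects
are invertible. Its group of isomorphism classes is $K^0(W)$, and the
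automorphism group of each object is $K^{-1}(W)$. Reversing the grading acts
by $-1$ on both groups. Homotopies and unitary isomorphisms of cycles give
morphisms, and a cycle which is invertible over all of $Y$ is canonically
isomorphic to $0$. Multiplication by a function $m:Y\to S^1$ acts on a cycle
of class $\alpha$ as $\alpha\cdot[m]$, where $[m]\in K^{-1}(Y)$. Permuting
equal summands acts trivially, since unitary groups are connected.

Write $W_1\boxplus W_2$ for the sum of two potentials on $\TT_1\times\TT_2$.
The tensor product of two cycles is invertible wherever one of the factors
is. It therefore defines a functor
$\V(W_1)\times\V(W_2)\to\V(W_1\boxplus W_2)$, which induces the external
product $\times$.

\begin{lemma}\label{l:kunneth}
If each $W_i$ is homogeneous of degree one under a one-parameter subgroup
$\R_{>0}\subset\TT_i$, then the external product
$K^*(W_1)\otimes K^*(W_2)\to K^*(W_1\boxplus W_2)$ is an isomorphism over
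$\Q$.
\end{lemma}

\proof
The open set $\{\re W_1>0\}\cup\{\re W_2>0\}$ is a union of orbits of
$\R_{>0}^2$. Its open subset $\{\re(W_1+W_2)>0\}$ meets each of these orbits
in a nonempty convex set. The inclusion is thus a homotopy equivalence, and
the K\"unneth formula for pairs applies.
\endproof

Let $\mathcal R$ be the ring of finite sums $\sum f_iq^{e_i}$ with $f_i\in R$
and real $e_i\ge0$. We write $O(q)$ for terms with exponents at least 1, and
$o(q)$ for terms with exponents greater than 1. A {\em complex} is a
$\Z/2$-graded free $\mathcal R$-module $C$ with a finite basis and an odd
operator $\delta$ satisfying
\begin{equation}\label{eq:curved}
\delta^2=qW\cdot\id+o(q).
\end{equation}
A morphism is an even map $c$ with $\delta c-c\delta=o(q)$. Its cone is again
a complex. Modulo $q$ these are ordinary complexes and chain maps. We call $c$
an {\em $\epsilon$-equivalence} if, modulo $q$, there is a chain map $c'$ in
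the opposite direction such that $cc'$ and $c'c$ are homotopic to
$q^\epsilon\cdot\id$.

Declare the basis orthonormal, give $q$ a small positive value, and put
$D=\delta+\delta^*$. For a unit vector $\xi$,
\begin{equation}\label{eq:norm}
|D\xi|^2=|\delta\xi|^2+|\delta^*\xi|^2+2q\re W+o(q).
\end{equation}
So $D$ is a cycle, and defines an object $[C]$ of $\V(W)$. Changing $\delta$
or a morphism by $o(q)$ has no effect on what follows, because the possible
changes form a vector space.

\begin{lemma}\label{l:transport}
For $\epsilon<\frac14$, an $\epsilon$-equivalence $c:C\to C'$ induces a
morphism $c_*:[C]\to[C']$. This is compatible with direct sums and with
tensoring by a fixed complex. Moreover:
\begin{enumerate}
\item $c_*$ depends only on the homotopy class of $c$ modulo $q$;
\item $(c_2c_1)_*=(c_2)_*(c_1)_*$ if $c_i$ is an $\epsilon_i$-equivalence and
$\epsilon_1+\epsilon_2<\frac14$;
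\item if $m\in R$ is a unit, $(q^\epsilon m\cdot\id)_*$ is the automorphism
$[C]\cdot[m]$.
\end{enumerate}
\end{lemma}

\proof
In the homotopy category modulo $q$, the element $q^\epsilon$ annihilates both
the inclusion $C'\to\Cone(c)$ and the projection $\Cone(c)\to C[1]$. By the
first fact, multiplication by $q^\epsilon$ on the cone factors through the
projection. By the second, $q^{2\epsilon}$ is then null-homotopic. So on the
cone
$$\delta k+k\delta=q^{2\epsilon}+O(q),$$
where $k$ is given by a universal formula in $c$, $c'$ and the homotopies.
Suppose that $D\xi=0$ on the cone at a point of $Y$, with $|\xi|=1$. By
\eqref{eq:norm}, both $|\delta\xi|$ and $|\delta^*\xi|$ are at most a constant
times $q^{1/2}$. The same bound then holds for
$$\langle k\xi,\delta^*\xi\rangle+\langle\delta\xi,k^*\xi\rangle
=q^{2\epsilon}+O(q),$$
which is impossible for small $q$. Hence the cycle of $\Cone(c)$ is
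invertible everywhere.

The homotopy $\Cone(sc)$, $0\le s\le1$, now gives a morphism
$\Theta_c:[C[1]]+[C']\to0$. Define $c_*$ by
$\Theta_c\circ(\id+c_*)=\Theta_{\id}$. This construction respects sums and
tensor products. Since the estimate is uniform in compact families, $c_*$ is
unchanged when $c$, $c'$ and the homotopies vary continuously. Linear
interpolation proves (1).

For (2), with $c_i:C_{i-1}\to C_i$, consider the equivalences
$$(\id\oplus c_2)\circ U_s\circ(c_1\oplus\id):C_0\oplus C_1\to C_1\oplus C_2,$$
where $U_s\in U(2)$ is a path from the identity to the transposition. They
join $c_1\oplus c_2$ to $c_2c_1\oplus\id$ followed by a transposition. The
transposition of $[C_1]+[C_1]$ is trivial, so (2) follows.

Finally, the cone of any nowhere vanishing function $g$ has
$D^2=D_C^2+|g|^2$. We may therefore deform $q^\epsilon m$ to the unitary
automorphism $m/|m|$, which gives (3).
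\endproof

\subsection{Floer complexes in families}\label{ss:floer}
Let $M$ be an exact symplectic manifold, not necessarily complete. Let
$K\subset M$ be a monotone Lagrangian torus with an orientation and a spin
structure, whose Maslov index 2 discs have area $a$. Its potential $W$ is a
function on $\TT=\mathrm{Hom}(H_1(K),\C^*)$; we may also restrict it to a
subtorus. A {\em test Lagrangian} is an exact, oriented, spin Lagrangian
submanifold $P$ which is closed as a subset of $M$. A family of these is a
closed submanifold of the product of $M$ with the parameter space, submersive
over the parameter space, with a fiberwise orientation and spin structure.

Choose a compact set $N$ containing $K$ in its interior, and a compact
neighborhood $N'$ of $N$. We fix the almost complex structure outside $N$ and
make all perturbations inside $N$. For a compact family of test Lagrangians,
the monotonicity lemma \cite{Si} provides $\hbar>0$, independent of $K$, such
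that curves of energy less than $\hbar$ which meet $N$ and have boundary on
$K\cup P$ stay in $N'$. {\em We always require $2a<\hbar$.} For affine
Lagrangians in a vector space this is no restriction, as $N'$ can be
arbitrarily large.

Floer theory below energy $2a$ then works as in the closed monotone case
\cite{Oh,FOOO}. After a small Hamiltonian perturbation, let $CF(P,K)$ be the
free $\mathcal R$-module on the intersection points, each with a chosen lift
to the universal cover of $K$. The operator $\delta$ counts rigid strips of
area $E\le a$, with weight $\pm q^{E/a}$ times the monomial recording the
boundary path in $K$. The only bubbles in one-dimensional moduli spaces are
Maslov index 2 discs on $K$ attached to constant strips. They give
\eqref{eq:curved}, with the appropriate sign convention.

Now let $P$ vary in a compact family, and let $K$ vary by Hamiltonian
isotopies inside $N$. By exactness, nearby test Lagrangians differ near $N'$
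by a small Hamiltonian isotopy. There are thus continuation maps between the
complexes for nearby parameters, for any auxiliary choices with small
perturbations. A solution of topological energy $E$ receives the weight
$q^{(E+\eta)/a}$, where the small number $\eta$ bounds the curvature term in
the energy identity, and only exponents at most 1 are retained. Up to small
powers of $q$ and homotopy modulo $q$, these maps are independent of choices
and compatible with composition. In particular they are
$\epsilon$-equivalences, with $\epsilon$ as small as we wish for sufficiently
close parameters.

Subdividing paths and homotopies and applying Lemma \ref{l:transport}, we see
that {\em a path of parameters induces a morphism of $\V(W)$ which depends
only on its homotopy class.} A loop has a {\em monodromy} in $K^{-1}(W)$. So
does a path at both ends of which $P\cap K=\emptyset$. These constructions
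have three properties.
\begin{itemize}
\item {\em Locality.} They depend only on a neighborhood of $N'$ in $M$. The
same is true of $W$.
\item {\em Additivity.} Disjoint unions of test Lagrangians give sums, since
the boundary of a strip on $P$ is connected. Reversing the orientation of $P$
reverses the grading.
\item {\em Products.} If $K_1$ and $K_2$ have the same constant $a$, then for
split data
$$CF(P_1\times P_2,K_1\times K_2)=CF(P_1,K_1)\otimes CF(P_2,K_2),$$
since a rigid strip is constant in one factor. When only one factor moves,
the continuation maps are tensored with the identity of the other.
\end{itemize}

\subsection{The invariant}\label{ss:tau}
Fix a Laurent polynomial $W$ in three variables whose exponents generate
$\Z^3$. A {\em marked torus} is a monotone Lagrangian torus $L\subset\C^3$,
with a spin structure and an identification $H_1(L)\cong\Z^3$ for which its
potential is $W$. The identification is determined by its effect on the
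exponents. So the number of markings of a torus is bounded in terms of $W$.

A bar over a symplectic manifold will denote reversal of the symplectic form.
The potential $\overline W$ of $L\subset\overline{\C^3}$ is obtained from $W$
by inverting the variables, up to a universal sign. We apply \S\ref{ss:floer}
to
$$K=L\times L\subset\overline{\C^3}\times\C^3,\qquad
P_v=\{(\xi,\xi+v)\},\quad v\in\C^3.$$
The potential of $K$ is $\mathbf W=\overline W\boxplus W$. For large $|v|$ we
have $P_v\cap K=\emptyset$. A path from $0$ to such a $v$ gives a morphism
$$d_L:[CF(P_0,K)]\to0,$$
which does not depend on the path or on its endpoint.

\begin{lemma}\label{l:diag}
For any two marked tori $L$ and $L'$, there is a canonical morphism
$\iota:[CF(P_0,L\times L)]\to[CF(P_0,L'\times L')]$. These morphisms are
compatible with composition and with changes of auxiliary data.
\end{lemma}

\proof
The diagonal $P_0$ meets $K$ cleanly along $L$. Perturb by a small positive
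Morse function $f$ on $L$. A strip from a critical point $p$ to a critical
point $p'$ unfolds to a disc on $L$. If this disc has Maslov index $2j$, the
strip has area $ja+f(p)-f(p')$ and index
$2j+\operatorname{ind}p-\operatorname{ind}p'$. Let $\delta_j$ be the matrix
over $R$ counting the rigid strips with a given $j\ge0$. It has degree $2j-1$
for the Morse grading, and
$$\delta_0^2=0,\qquad\delta_0\delta_1+\delta_1\delta_0=\mathbf W.$$
The rescaling $p\mapsto q^{f(p)/a}p$ is an $\epsilon$-equivalence from
$CF(P_0,K)$ to the complex $C_L$ with operator $\delta_0+q\delta_1$.

The differential $\delta_0$ computes the local Floer homology of the clean
intersection. This is the homology of $L$ with local coefficients in $R$,
twisted by a sign character $\chi$ \cite{Po,FOOO}. The torus $L$ is aspherical
and $\pi_1(L)$ injects into $H_1(K)$. Hence this homology is concentrated in
degree zero, where it is the coordinate ring $Q$ of
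$\{(\rho,\rho')\mid\rho\rho'=\chi\}$. Now $\mathbf W$ annihilates $Q$. Since
the exponents of $W$ generate $\Z^3$, this determines $\chi$, so $Q$ is the
same for $L$ and $L'$.

There is therefore a homotopy equivalence $c_0$ of degree zero between the two
free $\delta_0$-complexes. It is unique up to homotopy and multiplication by a
unit of $Q$, and such a unit lifts to a unit $m$ of $R$. The map
$\delta_1'c_0-c_0\delta_1$ is closed and has degree one. It is null-homotopic
because $\mathrm{Ext}_R^{-1}(Q,Q)=0$. Thus $c_0$ extends to a $0$-equivalence
$c_0+qc_1:C_L\to C_{L'}$, and this defines $\iota$. By Lemma
\ref{l:transport}, two choices differ by $[C_L]\cdot[m]$. This vanishes, since
$d_L$ shows that $C_L$ has class zero.

Compositions of equivalences of the form $c_0+qc_1$ have the same form. So do
the continuation maps for a change of auxiliary data, after rescaling and up
to a small power of $q$, by the same relation between area and index. This
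proves the compatibilities.
\endproof

\begin{definition}
For marked tori $L$ and $L'$, we set
$$\tau(L,L')=d_{L'}\circ\iota\circ d_L^{-1}\in\mathrm{Aut}(0)
=K^{-1}(\overline W\boxplus W).$$
\end{definition}

\begin{proposition}\label{p:inv}
We have $\tau(L,L'')=\tau(L,L')+\tau(L',L'')$. If the marked torus $L'$ is the
image of $L$ under a dilation or a symplectomorphism of $\C^3$, then
$\tau(L,L')=0$.
\end{proposition}

\proof
Additivity follows from Lemma \ref{l:diag}. A dilation identifies all the
complexes involved. A symplectomorphism agrees near $L$ with the time one map
of a compactly supported Hamiltonian isotopy $\psi_s$. Consider the family of
pairs $(P_v,\psi_sL\times\psi_sL)$ over a square, where $v$ runs along a long
segment starting at $0$. At the far end of the segment the complexes vanish.
For $v=0$, the maps $\psi_s\times\psi_s$ preserve $P_0$. Transporting the
auxiliary data by them makes the complex constant, so this side of the square
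induces $\iota$. Homotopy invariance gives $d_{L'}\circ\iota=d_L$.
\endproof

\section{A monotone torus in $X$ and its Floer complexes}\label{s:torus}

\subsection{The torus}
We apply the construction of \cite{Au} to our polynomial $h$.

\begin{lemma}\label{l:torus}
For small $\kappa$ there is a torus $T_{red}\subset\C^2$, $C^1$-close to
$\{|z|=|w|=1\}$, such that
$$T=\{(x,y,z,w)\in X\mid |x|=|y|,\ (z,w)\in T_{red}\}$$
is a $G$-invariant monotone Lagrangian torus. Its potential is $W_n$, where
the exponents of $\zeta_1,\zeta_2,t$ are the winding numbers of $z,w,x$.
\end{lemma}

\proof
The arguments of \cite[\S\S2--3]{Au} use only that $h^{-1}(0)$ is smooth,
misses the unit torus, and is transverse to its two families of Maslov index 2
discs. They give the following.

The reduction of $X$ by the circle $g_1g_2=1$ is $\C^2$, with the form
$\omega_0+\frac\kappa2dd^c|h|$. Moser's flow, generated by gradients of $|h|$,
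carries the unit torus to a monotone torus $T_{red}$. The two families of
discs persist; they are regular, each has count $+1$, and there are no other
discs of Maslov index 2. Projection to $\C^2$ preserves the areas and Maslov
indices of discs on $T$, so $T$ is monotone. A disc which meets $h^{-1}(0)$ in
$k$ points has $2^k$ lifts up to the circle action, according to whether $x$
or $y$ vanishes at each point. All lifts are regular, and for the standard
spin structure they count positively.

In our case the discs $\{|z|\le1\}\times\{\mathrm{pt}\}$ contain $b+1=n$
simple zeros of $h$, and the discs $\{\mathrm{pt}\}\times\{|w|\le1\}$ contain
one. The winding number of $x$ along the boundary of a lift is its number of
zeros. This gives $W_n$. Finally $|h|$ is $G$-invariant, so the Moser flow is
equivariant.
\endproof

\begin{lemma}\label{l:isotopy}
The torus $T$ is Lagrangian isotopic in $X$ to a product torus in a Darboux
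ball.
\end{lemma}

\proof
Each fiber of $u:X\to\C$ over $\C\setminus\{0,\frac12\}$ is a closed free
orbit of $(\C^*)^2$, and $\mu$ identifies its quotient by $G$ with $\R^2$. A
value $\nu\in\R^2$ and a simple loop $\ell\subset\C\setminus\{0,\frac12\}$
thus define a Lagrangian torus $\{\mu=\nu,\ u\in\ell\}$, and $T$ has this
form. Move $\nu$ into the sector $\nu_1>\nu_2>0$. For such $\nu$, the fibers
$u=0$ and $u=\frac12$ also meet $\mu^{-1}(\nu)$ in single free orbits, on
which $w=0$ and $y=0$ respectively. So $u$ identifies the reduced space with
$\C$, and $\ell$ can be moved to any simple loop. In an equivariant Darboux
ball at the origin, a product torus with radii $|x|>|y|\gg|w|$ is
$G$-invariant and has moment value in this sector.
\endproof

\subsection{A loop of test Lagrangians}
Let $\phi_i^r$ be the Liouville flow of $\lambda_i$ on $X$, for $i=0,1$, and
put
$$T_r=\phi_1^{-r}(T).$$
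These monotone tori all have potential $W_n$. As $r\to\infty$ they approach
the skeleton $S$, and their constants $a$ tend to zero. Each argument below
involves finitely many compact families of test Lagrangians. We first choose a
sufficiently thin neighborhood $N$ of $S$, and then take $r$ large enough for
all these families.

Consider
$$P=\{(x,y,z,w)\in X\mid y=\bar x,\ z>0,\ w>0\}\cong\R^3.$$
It is a component of the fixed locus of
$(x,y,z,w)\mapsto(\bar y,\bar x,\bar z,\bar w)$, and is closed because
$z^bw\ge\frac12$ on it. The involution reverses $\lambda_0$, so $P$ is a test
Lagrangian preserved by $\phi_0$. Let $P_\theta=(1,e^{i\theta})\cdot P$.

\begin{lemma}\label{l:loop}
For large $r$, the class of $CF(P,T_r)$ in $K^0(W_n)$ and the monodromy of the
loop $P_\theta$ in $K^{-1}(W_n)$ have infinite order.
\end{lemma}

\proof
The tori $\phi_1^{-s}\phi_0^{s-r}(T)$, $0\le s\le r$, lie in a compact set
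independent of $r$. They have the same disc areas and $X$ is simply connected,
so they form a Hamiltonian isotopy. We may therefore replace $T_r$ by the
$G$-invariant torus $\phi_0^{-r}(T)$.

The torus $T_{red}$ meets $\R_{>0}^2$ transversely in one point, close to
$(1,1)$, where $h>0$. Hence $P$ meets $T$, and also $\phi_0^{-r}(T)$, cleanly
in one circle of class $t$. After perturbation the complex has two generators.
The two entries of $\delta$ satisfy $\delta'\delta''=qW_n+o(q)$. The leading
coefficient of one of them, say $\delta'$, is the twisted Morse differential
of the circle, a unit times $1\pm t$. It must divide $W_n$, so the sign is $+$.

On $Y_+$ we have $\re(\delta'\delta'')>0$, so
$\delta'+s\,\overline{\delta''}\ne0$ there for $0\le s\le1$. Thus the cycle is
homotopic to the one given by $\delta'$ alone, and then to the one given by
its leading coefficient. Its class is $\pm\partial[1+t]$, where
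$\partial:K^{-1}(\TT_+)\to K^0(W_n)$ is the connecting map.

Transport all auxiliary data by $(1,e^{i\theta})$. The complex stays constant,
but after a full turn the lifts of the generators have moved by the class of
an orbit, which is $m=\zeta_1\zeta_2^{-b}$. By Lemma \ref{l:transport}(3), the
monodromy is $\pm\partial[1+t]\cdot[m]$. Both claims follow if this product
has infinite order. By the Chern character, it suffices to show that
$$d\log(1+t)\wedge d\log m\in H^2(F;\C),\qquad F=\{W_n=1\}\subset\TT_+,$$
is not the restriction of a class on $\TT$.

Put $\xi=\zeta_1(1+t)^n$, so that $1-\xi=\zeta_2(1+t)$ on $F$. Then
$F=\{t\ne0,-1\}\times\{\xi\ne0,1\}$. Let
$$e_1=d\log t,\quad e_2=d\log(1+t),\quad f_1=d\log\xi,\quad f_2=d\log(1-\xi).$$
The products $e_if_j$ form a basis of $H^2(F;\C)$. We have
$d\log\zeta_1=f_1-ne_2$ and $d\log\zeta_2=f_2-e_2$. Hence the image of
$H^2(\TT;\C)$ is spanned by
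$$e_1f_1,\qquad e_1f_2,\qquad e_2(f_1-nf_2).$$
Our class is $e_2(f_1-bf_2)$, which is not in this span because $b\ne n$.
\endproof

\subsection{Localization along the skeleton}
By locality, for large $r$ only the germ of a family of test Lagrangians along
$S$ matters. The same applies to $T_r\times T_r$ and $S\times S$. We need
three kinds of germs.

Let $E$ be a connected isotropic submanifold of a symplectic manifold of
dimension $2d$. Let $P_s$ be a germ of a path of oriented Lagrangian discs,
whose trace $\bigcup_sP_s\times\{s\}$ is transverse to $E\times\R$. If
$\dim E=d-1$, the intersection is a point, and we call the germ a
{\em crossing} of $E$. If $\dim E=d$, the intersection is a curve. We call the
germ a {\em birth} if $s$ has a nondegenerate minimum on this curve. Reversing
time in a birth gives a {\em death}.

\begin{lemma}\label{l:germs}
Assume $d\ge2$.
\begin{enumerate}
\item If $E$ is Lagrangian and contractible, the germs of oriented Lagrangian
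discs transverse to $E$ form two contractible families, distinguished by the
sign of the intersection.
\item Any two crossings of $E$ can be deformed into each other, up to
reversing orientation and time.
\item Any two births along $E$ can be deformed into each other, up to
reversing orientation.
\end{enumerate}
\end{lemma}

\proof
For (1) and (2), dilate in a Darboux chart in which $E$ is linear. This
deforms a disc to its tangent plane $\Pi$, and a crossing to a path
$\Pi+s\nu$. The Lagrangian planes transverse to a given one form an affine
space, which proves (1). In (2), the condition $\Pi\cap TE=0$ removes a subset
of codimension two from the Lagrangian Grassmannian. The velocity $\nu$ lies
on one of the two sides of the hyperplane $\Pi+TE$, and time reversal
exchanges these.

For (3), identify $E$ locally with the zero section of $T^*\R^d$, with fibers
transverse to $P_0$. Then $P_s$ is the graph of $dF_s$, where $F_s$ has a
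generic birth of critical points. After a change of coordinates depending on
$s$, and up to a function of $s$, we have
$F_s=\xi_1^3-s\xi_1+\sum_{i>1}\pm\xi_i^2$. Deform away the dependence of the
chart on $s$. Then rotate the lines $p_i=\pm2\xi_i$ to the fiber direction,
keeping them transverse to the zero section. The result is the product of the
parabola $p_1=3\xi_1^2-s$ with a cotangent fiber. This model is invariant
under reflection of $\xi_2$, so the orientation of the chart is immaterial.
\endproof

Let $\alpha\in K^0(W_n)$ be the class of the Floer complex of $T_r$ with a
small disc transverse to $B$. Let $\gamma\in K^{-1}(W_n)$ be the monodromy of
a crossing of $A$. By Lemma \ref{l:germs}, both are independent of the germs
up to sign.

\begin{proposition}\label{p:local}
For large $r$, the classes $\alpha$ and $\gamma$ have infinite order.
\end{proposition}

\proof
Perturb the loop $P_\theta$ by small Hamiltonian isotopies. We can arrange
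that its four-dimensional trace misses $\{o\}\times S^1$ and is transverse to
$A\times S^1$ and $B\times S^1$. Both intersections are then compact, and we
can assume that $\theta$ is a Morse function on the second. Near $S$, the loop
is the disjoint union of finitely many crossings of $A$ and a loop near $B$.
The latter consists of motions of transverse discs, births and deaths. For
generic $\theta$ only transverse discs are present, so the class of
$CF(P,T_r)$ is a multiple of $\alpha$. We will show that the loop near $B$ has
trivial monodromy. The monodromy of $P_\theta$ is then a multiple of $\gamma$,
and Lemma \ref{l:loop} finishes the proof.

By Lemma \ref{l:germs}(1), each transverse disc gives an object canonically
identified with one of two objects $\alpha_+,\alpha_-$ of $\V(W_n)$. A birth
gives a morphism $0\to\alpha_++\alpha_-$. We claim that this morphism is the
same for all births.

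To see this, replace $X$ by $X\times T^*S^1$ and $T_r$ by its product with the
zero section, using only the trivial local system on $S^1$. Multiplying all
test Lagrangians by a cotangent fiber changes none of the complexes or
morphisms. Apply Lemma \ref{l:germs}(3) to the product of $B$ with an arc of
$S^1$. It deforms the product of any birth with the fiber into the product of
a fixed positive disc transverse to $B$ with a birth in $T^*S^1$, oriented in
one of two ways. The resulting morphism is the tensor product of $\alpha_+$
with a morphism $0\to1+(-1)$ in the groupoid associated with a point. There is
only one such morphism, because $K^{-1}(\mathrm{pt})=0$. This proves the
claim.

Use this morphism to cancel positive discs against negative ones. The order of
the discs is irrelevant, since permutations of equal summands act trivially.
The objects along the loop near $B$ are now all identified with one fixed
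object, and each motion, birth and death acts as the identity.
\endproof

The same proofs apply to $T_r\subset\overline X$, which has the same skeleton.
They give classes $\bar\alpha\in K^0(\overline W_n)$ and
$\bar\gamma\in K^{-1}(\overline W_n)$ of infinite order.

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

Fix a symplectic embedding $e:X_0\to\C^3$ as in Proposition \ref{p:flex}, and
an integer $k\ge1$. We modify $e$ by pushing $A$ through $B$.

Choose disjoint connected open sets $U_1,\dots,U_k\subset\C^3$, each meeting
both $e(A)$ and $e(B)$, whose closures miss $e(o)$. In each $U_i$ choose a
compactly supported Hamiltonian isotopy $\psi^i_s$, $0\le s\le1$, with the
following property: $\psi^i_se(A)$ meets $e(B)$ at exactly one time and in one
point, this time lies in $(0,1)$, and the trace of the isotopy is transverse
to $e(B)$. To obtain it, move a point of $e(A)$ transversely through $e(B)$,
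perturb the isotopy to be generic, and stop just after the first intersection.

For $I\subset\{1,\dots,k\}$, let $\psi_s$ perform the isotopies with $i\in I$
one after another. Let $M$ be a thin neighborhood of $S$, obtained by flowing
the interior of $X_0$ backwards. It is simply connected. Away from a
neighborhood of $o$ whose image misses the $U_i$, it is the disjoint union of
a part $M_A$ near $A$ and a part near $B$. Define symplectic immersions
$$e_s:M\to\C^3,\qquad e_s=\psi_s\circ e\ \text{ on }M_A,\qquad
e_s=e\ \text{ elsewhere}.$$
The map $e_1$ is injective on $S$, so it is an embedding if $M$ is thin
enough. For large $r$, put
$$L_I=e_1(T_r).$$
Since $M$ is simply connected, $L_I$ is monotone. By locality it is a marked
torus with potential $W_n$.

\begin{lemma}\label{l:cross}
For large $r$ there are signs $\epsilon_i,\epsilon_i'$, independent of $I$,
such that
$$\tau(L_\emptyset,L_I)=\sum_{i\in I}
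\bigl(\epsilon_i\,\bar\alpha\times\gamma+\epsilon_i'\,\bar\gamma\times\alpha\bigr).$$
\end{lemma}

\proof
Test the torus $T_r\times T_r\subset\overline M\times M$ against
$$P_{s,v}=\{(\xi,\eta)\in M\times M\mid e_s(\eta)-e_s(\xi)=v\}.$$
These are the preimages of the $P_v$ under local symplectomorphisms, and they
are exact because $H^1(M)=0$. Let $(s,v)$ range over a square, with
$0\le s\le1$ and $v$ on a segment starting at $0$. Take the segment so long
that $P_{s,v}$ is empty at its far end. By locality, the sides $s=0$ and $s=1$
induce $d_{L_\emptyset}$ and $d_{L_I}$.

On the side $v=0$, the Lagrangian $P_{s,0}$ is the disjoint union of the
diagonal and the set $Q_s$ of double points of $e_s$. The diagonal contributes
a constant complex. By locality, the complexes $C_{L_\emptyset}$ and $C_{L_I}$
in the proof of Lemma \ref{l:diag} can both be computed from it. We may then
take $c_0+qc_1=\id$ in that proof, so the diagonal contributes exactly
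$\iota$. Since $Q_0=Q_1=\emptyset$, homotopy invariance shows that
$\tau(L_\emptyset,L_I)$ is minus the monodromy of $Q_s$.

Near $S\times S$, the path $Q_s$ consists of one crossing of $B\times A$ and
one crossing of $A\times B$ for each $i\in I$. These germs depend only on $i$.
By Lemma \ref{l:germs}(2), the first can be deformed, up to orientation and
time reversal, to the product of a disc transverse to $B$ with a crossing of
$A$. By the product property its monodromy is $\pm\bar\alpha\times\gamma$. In
the same way the second has monodromy $\pm\bar\gamma\times\alpha$.
\endproof

The potential $W_n$ is homogeneous of degree one in $(\zeta_1,\zeta_2)$. By
Lemma \ref{l:kunneth} and Proposition \ref{p:local}, the classes
$\bar\alpha\times\gamma$ and $\bar\gamma\times\alpha$ are nonzero over $\Q$
and lie in different K\"unneth summands. The sum $\sum_{i\in I}\epsilon_i$
takes $k+1$ values as $I$ varies. Proposition \ref{p:inv} therefore gives
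$k+1$ pairwise inequivalent marked tori among the $L_I$.

Dilate all the tori obtained in this way, for all $k$, so that they have the
prescribed monotonicity constant. The number of markings of a torus is bounded
independently of $k$. Hence these tori fall into infinitely many classes under
symplectomorphisms. We choose $L_0,L_1,\dots$ in distinct classes; they
satisfy (1).

For (2), note that for large $r$ the map $\phi_1^{-r}$ carries the isotopy and
the Darboux ball of Lemma \ref{l:isotopy} into $M$. Applying $e_1$, we see
that $L_I$ is Lagrangian isotopic to a product torus in a symplectically
embedded ball in $\C^3$. Such an embedding is symplectically isotopic to the
standard inclusion.

For (3), we remove the double points using the extra coordinate $z_4$. Let
$\chi_i$ be a function supported in $U_i$ and equal to 1 at the $i$-th
crossing point. Let $\eta_i(s)$ be a function supported near the $i$-th
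crossing time and nonzero at that time. Compose $\psi_s\times\id$ with the
time $\eta_i(s)$ flows of the Hamiltonians $\chi_i\re z_4$, for $i\in I$. On
$\{z_4=0\}$ these flows fix the first three coordinates and translate
$\operatorname{Im}z_4$ by $\pm\eta_i(s)\chi_i$. Using the modified isotopy on
$M_A\times\C$, we get symplectic immersions $M\times\C\to\C^4$ which join
$e_0\times\id$ to $e_1\times\id$ and are all injective on $S\times\{0\}$. They
are therefore embeddings on a fixed neighborhood of $S\times\{0\}$.

For large $r$ this neighborhood contains the monotone torus $T_r\times S^1$.
Its images join $L_\emptyset\times S^1$ to $L_I\times S^1$ through monotone
tori with the same constant, and such an isotopy is Hamiltonian. Finally, the
tori $L_\emptyset=e(T_r)$ for different $r$, dilated to the same constant, are
Hamiltonian isotopic for the same reason. This proves (3).
\qed

\section{Comments on the construction}\label{s:comments}

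In \cite{Au} the conic bundle is $\C^3$ itself. Here we let it have topology
and recover an embedding in $\R^6$ from the Eliashberg--Murphy theorem. This
was suggested by the result of Casals and Murphy \cite{CM} that the varieties
$\{xy=z^bw-1\}$ are flexible for $b\ge2$. Those varieties are homotopy
equivalent to $S^3$. The additional factor $z$ in $h$ creates a 2-cycle, and a
2-cycle can link a 3-cycle in $\R^6$. Lemma \ref{l:cross} says that the torus
remembers changes in this linking number, although by Lemma \ref{l:isotopy} it
can be moved into a ball of $X$ once monotonicity is dropped.

The invariant $\tau$ is a kind of torsion. The potential determines the
$K$-theoretic object attached to the Floer complex of a torus with itself, and
a displacement of the torus trivializes that object. Two such trivializations
differ by an odd $K$-theory class. Torsion invariants in Lagrangian Floer
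theory were studied by Sullivan \cite{Su}, and for monotone Lagrangians with
vanishing Floer homology by Charette \cite{Cha}. The passage from a matrix
factorization to a topological $K$-theory class on the Milnor fiber, by adding
adjoints, appears in the work of Buchweitz and van Straten \cite{BvS}.

For $\tau$ to have infinite order, $K^*(W)\otimes\Q$ must be nonzero in both
parities. For $W_n$, the even class comes from the factorization
$$W_n=(1+t)\,\bigl(\zeta_1(1+t)^{n-1}+\zeta_2\bigr)$$
into two factors with disjoint zero sets. By contrast, consider the potentials
$\zeta_1(1+t)^n+\zeta_2$ of Auroux's tori with $n\ge1$, which include that of
the product torus. For these, $K^*(W)\otimes\Q$ is one-dimensional, so $\tau$
takes values in a finite group. Whether these potentials determine their tori
is left open, as is the existence of a Lagrangian torus in $\R^6$ which is not
Lagrangian isotopic to a product.

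\end{document}
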